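\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{defn}[dfn]{Definition}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}

\newcommand{\cU}{{\cal U}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cP}{{\cal P}}

\begin{document}

\title{Undecidable Isotopy of Surfaces via Folding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm decides whether two closed embedded surfaces in the connected sum of six copies of $S^2\times S^1$ are isotopic. The same holds in every closed orientable $3$-manifold with at least six such summands, and in every closed orientable Seifert fibered space over an orientable base of genus at least four. The reason is that every finitely generated subgroup of a certain $F_2\times F_2<\mathrm{Out}(F_6)$ is, up to finite index, the stabilizer of a surface.
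\end{abstract}

\section{Introduction}

Let $W_n$ be the connected sum of $n$ copies of $S^2\times S^1$. Two kinds of surfaces in $W_n$ are completely understood. Essential spheres are isotopic as soon as they are homotopic, by Laudenbach \cite{Lau}. Heegaard surfaces are determined by their genus. Hensel and Schultens \cite{HS} prove the latter fact alongside their proof of Scharlemann's Strong Haken Theorem \cite{Scha}, which says that spheres and Heegaard surfaces can always be made compatible.

An arbitrary closed separating surface becomes a Heegaard surface of a submanifold once it is compressed as far as possible to both sides. One may therefore hope to classify all surfaces, at least algorithmically, in a manifold as simple as $W_n$. Isotopy is known to be decidable for incompressible surfaces in irreducible manifolds and for surfaces of genus at most two in $S^3$; see Baroni \cite{Bar}, who settled genus two. Colding, Gabai and Ketover \cite{CGK} classify the irreducible Heegaard splittings of non-Haken hyperbolic manifolds algorithmically. We show that no such classification exists for surfaces in $W_n$.

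\begin{thm}[Undecidability]\label{main}
Let $M$ be a closed orientable $3$-manifold which either has at least six $S^2\times S^1$ summands, or is Seifert fibered over an orientable base of genus at least four. Then $M$ contains a closed connected separating surface $S$ such that no algorithm decides whether a given surface in $M$ is isotopic to $S$. This remains true if the given surface is known to be the image of $S$ under a homeomorphism of $M$.
\end{thm}

Here $M$ has a fixed triangulation, and a surface is given as a subcomplex of a subdivision with rational vertices.

The theorem comes from a statement about stabilizers. The mapping class group of $W_n$ maps onto $\mathrm{Out}(F_n)$ with finite kernel \cite{Lau}. An essential sphere is stabilized by the stabilizer of a free splitting, and a Heegaard surface by the whole group. Other surfaces behave very differently. Write $F_6=\Gamma_1*\Gamma_2*\langle t_1\rangle*\langle t_2\rangle$ with $\Gamma_i$ free of rank two, and embed $\Gamma_1\times\Gamma_2$ in $\mathrm{Out}(F_6)$ by letting $(\gamma_1,\gamma_2)$ fix both $\Gamma_i$ and send $t_i$ to $\gamma_i^{-1}t_i$.

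\begin{thm}[Stabilizers]\label{stab}
For every finitely generated subgroup $H$ of $\Gamma_1\times\Gamma_2$ there is a closed connected surface in $W_6$ such that the image in $\mathrm{Out}(F_6)$ of the stabilizer of its isotopy class contains $H$ as a subgroup of finite index.
\end{thm}

Undecidability then follows from Mihailova's subgroups of $F_2\times F_2$ \cite{Mih}. Our arguments say nothing about $S^3$ or about $W_n$ for $n\le5$, and we do not estimate the genus of $S$.

\medskip The surface is a Heegaard surface of a submanifold which works like a circuit. Two ``pebbles'' move in two copies of (surface)$\,\times S^1$. Each move requires certain handles to be attached before others, and the rest of the submanifold allows only those orders which keep the pair of pebbles on a prescribed graph. The main difficulty is to show that no isotopy does more than this. For that we prove a uniqueness statement for folding sequences (Proposition~\ref{folding}), which reduces an arbitrary isotopy to exchanges of two consecutive handles.

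Several ingredients come from earlier work. Twisting along tori is a known source of non-isotopic Heegaard splittings \cite{MS,BDT}, and Nielsen equivalence is a standard way to tell splittings apart \cite{LM}. Carrying a Seifert fiber along annuli into neighboring pieces, in order to save handles there, appears in \cite{SW}. The folds are those of Stallings \cite{Sta}, as extended to actions on trees in \cite{BF,KWM}. The gates are in the spirit of the constraint logic of Hearn and Demaine \cite{HD}.

\section{Heegaard Splittings and Pushing Maps}

This section fixes our way of describing Heegaard splittings, and introduces the homeomorphisms that will move them.

\subsection{Runs}

\begin{defn}[Run]
Let $Z$ be a compact connected orientable $3$-manifold with $\partial Z=\partial_-Z\sqcup\partial_+Z$. A \emph{run} is a sequence of submanifolds $U_0\subset\dots\subset U_r$ of $Z$ with the following properties. The manifold $U_0$ is a collar of $\partial_-Z$ with $2$-handles attached. Each $U_j$ arises from $U_{j-1}$ by attaching one $1$-handle and then at most one $2$-handle. The complement of $U_r$ is a collar of $\partial_+Z$.
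\end{defn}

We freely enlarge $U_j$ by isotopy, and then say that it \emph{absorbs} the added region. Sliding the $1$-handles off the $2$-handles turns a run into a Heegaard splitting $Z=V\cup_SV'$, in which the compression body $V$ is a collar of $\partial_-Z$ with $r$ one-handles. This is amalgamation \cite{Schu}, and the result is well defined up to isotopy \cite[Proposition 3.1]{Lac}. In particular, the isotopy class of $S$ is unchanged by the following moves.
\begin{enumerate}
\item[(R1)] Isotope the run.
\item[(R2)] Exchange two consecutive steps whose handles are attached disjointly.
\item[(R3)] If $U_{j+1}$ arises from $U_{j-1}$ by two $1$-handles alone, choose these two handles differently.
\end{enumerate}

\subsection{Pushing Maps}

Let $\Sigma$ be a torus with one boundary component, and let $\Gamma=\pi_1(\Sigma)$. Choose a disk $D$ in the interior of $\Sigma$, and let $B$ be the complement in $\Sigma$ of a smaller concentric open disk. We call $B\times S^1$ a \emph{block}. Its boundary consists of the \emph{outer} torus $\partial\Sigma\times S^1$ and an \emph{inner} torus. For $\gamma\in\Gamma$, drag $D$ around $\gamma^{-1}$ without rotating it relative to a fixed trivialization of $T\Sigma$. The product of the resulting homeomorphism of $B$ with the identity of $S^1$ fixes the boundary of the block.

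If $M$ contains two disjoint blocks, with groups $\Gamma_1,\Gamma_2$, we obtain homeomorphisms $\varphi_\gamma$ of $M$ for $\gamma\in\Gamma_1\times\Gamma_2$. Up to isotopy, $\gamma\mapsto\varphi_\gamma$ is a homomorphism.

\begin{defn}[Admissible pair]
Let $\Pi$ be the quotient of $\pi_1(M)$ by the normal closure of the fundamental groups of the two inner tori. The pair of blocks is \emph{admissible} if its complement is connected and both induced maps $\Gamma_i\to\Pi$ are injective.
\end{defn}

Choose a tree $\tau$ in the complement which joins the four tori, and use it as base point. Let $t_i$ be a loop which enters the $i$-th block from $\tau$ through the outer torus and returns to $\tau$ through the inner torus. By van Kampen's theorem, $\Pi=\Pi_0*\langle t_1\rangle*\langle t_2\rangle$ with $\Gamma_1,\Gamma_2\le\Pi_0$, and
\begin{equation}\label{action}
\varphi_\gamma\text{ fixes }\Pi_0\text{ and sends }t_i\text{ to }\gamma_i^{-1}t_i .
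\end{equation}

\begin{lem}\label{examples}
Each manifold in Theorem~\ref{main} contains an admissible pair. For $W_6$ we can arrange that $\Pi=\pi_1(W_6)$ and $\Pi_0=\Gamma_1*\Gamma_2$.
\end{lem}

\begin{proof}
We have $W_2=\partial(\Sigma\times D^2)=(\Sigma\times S^1)\cup(\partial\Sigma\times D^2)$. So $W_2$ contains a block whose complement is an outer and an inner solid torus. Remove a ball from each of these and identify the two spheres. This gives a block in $W_3$ with connected complement, and every loop in its inner torus is null-homotopic. Now take the connected sum, away from the blocks, of two such manifolds and any third manifold.

A base of genus at least four contains two disjoint copies of $B$ which avoid the cone points and have connected complement. Take their preimages. Cutting the underlying surface of the base along the two inner curves and capping off leaves a closed surface of genus at least two, in which both copies of $\Sigma$ are essential. Hence the $\Gamma_i$ inject into $\Pi$.
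\end{proof}

The following is the general form of our result.

\begin{thm}[Realization]\label{real}
Let $M$ be a closed orientable $3$-manifold with an admissible pair of blocks, and let $H\le\Gamma_1\times\Gamma_2$ be finitely generated. There is a closed connected separating surface $S\subset M$ such that $H$ is a subgroup of finite index in $\{\gamma:\varphi_\gamma(S)\text{ is isotopic to }S\}$.
\end{thm}

\section{Folding}\label{sec:fold}

This section is purely algebraic. Let a group $G$ act without inversions on a tree $T$, and let $K_1,\dots,K_s$ be infinite cyclic subgroups fixing vertices $p_1,\dots,p_s$. Let $F$ be the free product of the $K_j$ and a finitely generated free group, and let $\theta\colon F\to G$ be an epimorphism which is the identity on each $K_j$. Stabilizers are written $G_x$.

\subsection{Chains}

If $a$ is a point of a $G$-set, let $T_a$ be the set of points of $T$ fixed by some nontrivial element of $G_a$. A pair of points $(a,b)$ is \emph{local} if $T_a\cap T_b\neq\emptyset$. It is a \emph{loop} if $b=ga$ for some $g\in G$ which fixes a vertex of $T_a$. Pairs are considered up to order and translation.

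\begin{defn}[Chain]
A \emph{chain} is a sequence of $G$-sets $\cU_0\to\dots\to\cU_r$, starting with $\cU_0=\bigsqcup_jG/K_j$, together with local pairs $\pi_j$ in $\cU_{j-1}$, such that $\cU_j$ arises by identifying the two points of $\pi_j$ equivariantly.

Suppose that $\pi_{j+1}$ is the image of a local pair $\pi$ in $\cU_{j-1}$. Identifying first $\pi$ and then the image of $\pi_j$ gives another chain, with the same $G$-sets apart from $\cU_j$. We call this change a \emph{swap}.
\end{defn}

For a $G$-set $\cU$, let $\cT(\cU)=\bigsqcup_{a\in\cU}T_a$. This is a $G$-graph over $T$.

\begin{rem}\label{recognize}
Suppose that a $G$-graph maps equivariantly and locally injectively to $T$, and that all its cells have nontrivial stabilizers. Suppose also that, at each vertex $w$, every edge of $T$ at the image of $w$ which is fixed by a nontrivial element of $G_w$ lifts to an edge at $w$. Then the graph is $\cT(\cU)$, where $\cU$ is its set of components. Indeed, a component $a$ embeds as a $G_a$-invariant subtree, and an element of $G_a$ fixing a point outside this subtree would fix the segment from that point to the subtree.
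\end{rem}

\subsection{Histories}

Take an $F$-tree with vertex set $\bigsqcup_jF/K_j$, trivial edge stabilizers and finitely many orbits of edges. Its quotient by $\ker\theta$ is a $G$-graph. Map this graph equivariantly to $T$, sending $gK_j$ to $gp_j$ and each edge to a nonconstant edge path, and subdivide so that edges map to edges. We call the result a \emph{diagram} of $\theta$.

A cell of a $G$-graph over $T$ is \emph{active} if its stabilizer is nontrivial. The active cells form a subgraph, the \emph{core}. In all graphs below the core maps locally injectively to $T$. Each of its components $a$ therefore embeds, and a cell of $a$ over a cell $x$ of $T$ has stabilizer $G_a\cap G_x$. A \emph{node} is either a component of the core or an inactive vertex. Nodes of the second kind are \emph{free}, and for a free node $a$ we let $T_a$ be its image in $T$.

There are two kinds of \emph{steps}.
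\begin{enumerate}
\item \emph{Activation} of an inactive edge $e$. It is available if some $g\ne1$ fixes an endpoint of $e$ and the image of $e$ in $T$. It identifies $e$ with $ge$. Its \emph{pair} consists of the nodes containing the endpoints of $e$.
\item A \emph{fold} of two inactive edges in different orbits which have a common endpoint and the same image in $T$. It identifies them. Its \emph{pair} consists of the nodes containing their other endpoints.
\end{enumerate}
Identifications are made equivariantly. Afterwards we make the identifications among active edges that are needed for the core to be locally injective again. In particular, the result of an activation does not depend on $g$. A step lowers the number of orbits of inactive edges by one. Its pair is local, and its effect on the $G$-set of nodes is to identify this pair.

A step is \emph{silent} if its two nodes lie in different orbits and one of them is free. Such a step does not change the $G$-set of core components. A step is a \emph{join} if both nodes are core components. A \emph{history} is a maximal sequence of steps. If all its steps are silent or joins, then its joins form a chain, and we say that the history \emph{yields} this chain.

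\begin{prop}\label{folding}
Let $\cP$ be a set of chains which is closed under swaps, and in which no pair is a loop. If one history of one diagram of $\theta$ yields a chain in $\cP$, then so does every history of every diagram of $\theta$.
\end{prop}

\begin{proof}
Call a history good if it yields a chain in $\cP$.

\paragraph{Changing the history} Fix a diagram and a sequence of steps leading to a graph $\cC$. We show that if one completion to a history is good, then all are. We use induction on the number of orbits of inactive edges of $\cC$. Call a step at $\cC$ good if some completion beginning with it is good; by induction, all such completions then are. Let $\alpha$ be a good step and $\beta$ another step. We must show that $\beta$ is good.

Assume first that they are not two folds involving the same two orbits of edges. Then $\beta$ induces a step $\beta'$ after $\alpha$, and $\alpha$ induces a step $\alpha'$ after $\beta$. The only change of kind is that a fold of $e,e'$ becomes the activation of $e'$ once $e$ has been activated. Both orders lead to the same graph, and the pairs of $\alpha',\beta'$ are the images of the pairs of $\alpha,\beta$. Take a good completion beginning with $\alpha,\beta'$, and replace these two steps by $\beta,\alpha'$. There are four cases.
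\begin{itemize}
\item Both $\alpha$ and $\beta'$ are silent. The two pairs form a forest on the set of orbits of nodes, with at most one non-free orbit in each component. So $\beta$ and $\alpha'$ are silent as well.
\item The step $\alpha$ is a join and $\beta'$ is silent. Then $\beta$ is silent and $\alpha'$ is the same join.
\item The step $\alpha$ is silent, with pair $(u,b)$ where $u$ is free, and $\beta'$ is a join. If the pair of $\beta$ avoids the orbit of $u$, the chain is unchanged. This pair cannot be $(u,gu)$, since $g$ would fix $T_u\subset T_b$ and the pair of $\beta'$ would be a loop. So in the remaining case it is $(u,c)$, where $b$ and $c$ are core components. Then $\beta$ is silent and $\alpha'$ joins $(c,b)$, and again the chain is unchanged.
\item Both are joins. Then the chain changes by a swap.
\end{itemize}
Thus $\beta$ is good.

Now let $\alpha$ fold $e,e'$ and let $\beta$ fold $e,ge'$, with $g\neq1$. Then $g$ fixes the image of $e$. Suppose that the common endpoints for the two folds are opposite ends of $e$. Then the pair of $\alpha$ has the form $(a,ga)$ with $g$ fixing a vertex of $T_a$, which is impossible for a good step. So they are the same end, and $g$ fixes it. The activation of $e$ is then available. By the previous case it is good, and by that case again so is $\beta$.

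\paragraph{Changing the diagram} Insert a backtrack into the path of an edge of a diagram $\cC$. One silent fold turns the new diagram into $\cC$ with an extra orbit of edges, each ending in a free vertex of valence one. Any history of $\cC$ can be carried out in this graph, and is completed by at most one silent step. So one diagram has a good history if and only if the other does. Two paths in $T$ with the same endpoints become equal after inserting backtracks, so the choice of paths is irrelevant.

Finally, any two of our $F$-trees are related by sliding edges over edges in other orbits \cite[Theorem 7.2]{GL}. After a slide, map the new edge to the concatenation of the two old paths. Silent folds then recover the old diagram.
\end{proof}

\section{The Submanifold}

From now on $M$, the two blocks and $H$ are as in Theorem~\ref{real}. We construct the submanifold of which $S$ will be a Heegaard surface.

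\subsection{Tracks}

\begin{lem}\label{tracks}
There are finite simplicial graphs $R_1,R_2$, each a spine of $\Sigma$, a subgraph $C$ of the $1$-skeleton of $R_1\times R_2$ containing all vertices, and a vertex $x_0$, such that the image of $\pi_1(C,x_0)$ in $\Gamma_1\times\Gamma_2$ is $H$.
\end{lem}

\begin{proof}
Start with two copies of a simplicial spine with base vertex $*$. Represent each member of a nonempty finite generating set of $H$ by a closed path
\[(v_0,w_0),\ (v_1,w_0),\ (v_1,w_1),\ \dots,\ (v_n,w_n),\qquad n\geq 3,\]
where consecutive $v_j$ are equal or adjacent, likewise the $w_j$, and $v_j=w_j=*$ for $j=0,1,n-1,n$. Attach new edges at $v_j$ and at $w_j$, with free ends $a_j$ and $b_j$. These are all distinct, except that $a_0=a_n$ and $b_0=b_n$ are shared by all generators. This defines $R_1$ and $R_2$.

Let $\alpha_j$ be the arc of length two or three from $a_{j-1}$ to $a_j$, and define $\beta_j$ likewise. The arcs $\alpha_j\times b_{j-1}$ and $a_j\times\beta_j$ form an embedded loop at $x_0=(a_0,b_0)$ which represents the generator. Two of these loops meet only in their first and last edges. Let $C$ be their union together with all vertices.
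\end{proof}

We call $R_1,R_2$ the \emph{tracks}. A pair $(e,v)$, consisting of an edge of one track and a vertex of the other, is \emph{forbidden} if the corresponding edge of $R_1\times R_2$ is not in $C$.

\subsection{Hubs and Gates}

We glue pieces along annuli in their boundaries, called \emph{ports}. A \emph{hub} is a solid torus with disjoint longitudinal ports. A \emph{gate} is a product $\Phi\times[0,1]$ of one of three kinds.
\begin{enumerate}
\item An \emph{AND gate}. Here $\Phi$ is a pair of pants. The components of $\partial\Phi\times[0,1]$ are two inputs and one output.
\item A \emph{switch}. Here $\Phi$ is a four-holed sphere, and three components $k,k',k''$ of $\partial\Phi\times[0,1]$ are inputs. Choose non-isotopic curves $o,o'$ which both separate $k,k'$ from the other two boundary components. The outputs are neighborhoods of $o\times0$ and $o'\times1$ in the two faces.
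\item A \emph{door}. Here $\Phi$ is a one-holed torus with curves $m,c$ meeting once. The inputs are neighborhoods of $m\times0$ and $c\times1$ in the two faces. The output is $u=\partial\Phi\times[0,1]$.
\end{enumerate}
In each case the gate is a regular neighborhood of its inputs together with arcs joining them.

In the $i$-th block, view $\Sigma$ as a neighborhood of $R_i$, made of a disk $D_v$ for each vertex and a band for each edge. For each vertex and each edge, choose an arc of $\partial\Sigma$ on the corresponding disk or band, and use its product with $S^1$ as a port. Put one more port of this form on the inner torus.

Let $\lambda_i$ be the core curve of the annulus $D\cap B$, times a point of $S^1$. The complement of $N(\lambda_i)$ in $(D\cap B)\times S^1$ is the product of a pair of pants with a circle parallel to $\lambda_i$. We call it the $i$-th \emph{pebble}, and call $\overline{\Sigma-D}\times S^1$ the $i$-th \emph{track piece}. The output of the pebble is the port on the inner torus.

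Every output gets a hub of its own, unless stated otherwise. A \emph{source} is a new hub attached to a single input. The \emph{conjunction} of a list of hubs is a row of AND gates: start with a source, combine it with the hubs of the list one after another, and finally combine the result with another source. The last gate is the \emph{buffer} of the conjunction. Now assemble an oriented manifold $X$ from the two blocks as follows.
\begin{enumerate}
\item Attach an AND gate to the output hubs of the two pebbles. Call its output hub $\kappa$.
\item For each forbidden pair $(e,v)$ take a switch, with $k,k'$ attached to sources and $k''$ attached to $\kappa$. Assign one of its output hubs to $e$ and the other to $v$.
\item For each edge $e$ take a door, with $m$ attached to the port of $e$. Call its output hub $u_e$.
\item For each vertex $v$ form the conjunction of the hubs assigned to $v$. Attach the output of its buffer directly to the port of $v$.
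\item For each edge $e$ form the conjunction of the hubs assigned to $e$ and of all hubs $u_{e'}$ with $e'$ in the same track, including $u_e$. Attach its output hub $c_e$ to the input $c$ of the door of $e$.
\end{enumerate}
Let $J\subset X$ be the link formed by $\lambda_1,\lambda_2$ and the cores of the sources.

Informally, a pebble can cross an edge only when its door is open. Both pebbles are needed to reach $\kappa$, and until then each switch serves only one of its outputs. This keeps the pebbles on $C$. The hubs $u_e$ ensure that all doors of a track are anchored before any of them opens, so that the track itself cannot move.

\subsection{The Embedding}\label{sec:embed}

The manifold $X$ arises from the blocks and some solid tori by attaching $1$-handles. To see this, note that a buffer together with its source is a thickened pair of pants glued along two of its boundary annuli, which amounts to a $1$-handle. Remove these. The rest is built from the blocks, the other sources and the hubs $c_e$, by attaching in turn the doors, the gate of $\kappa$, the switches and the other AND gates along their inputs. Each such attachment adds $1$-handles, and each output hub is only a collar.

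Embed $X$ in $M$, extending the inclusion of the blocks. (If the orientations disagree on a block, reflect its $S^1$ factor.) Put the solid tori in a small ball on $\tau$, and let the $1$-handles follow arcs homotopic into $\tau$. The part of $X$ outside the blocks connects the four tori. Hence the image of $\pi_1(X)$ in $\Pi$ contains $\Gamma_1,\Gamma_2,t_1,t_2$. Following the order of construction above shows that all hubs, gates and components of $J$ have trivial image in $\Pi$.

We use a theorem of Myers \cite{Mye}. In a compact connected orientable $3$-manifold without boundary spheres, any nonempty system of proper arcs is homotopic rel endpoints to one whose exterior is \emph{excellent}: Haken, irreducible, boundary irreducible, anannular and atoroidal. So we may assume that $E_+=\overline{M-X}$ is excellent. In each component of $N(J)$ choose an arc with excellent exterior, and let $E_-$ be the union of these exteriors. Put
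\[Z=\overline{M-(E_-\cup E_+)},\qquad \partial_\pm Z=\partial E_\pm .\]
Thus $Z$ is the exterior of $J$ in $X$, with one $1$-handle attached to each component of $\partial N(J)$.

\subsection{The Group}

Let $G$ be the quotient of $\pi_1(X-J)$ obtained by killing the meridians of the cores of the sources and the circle factors of the two pebbles. It is the fundamental group of a graph of groups with infinite cyclic edge groups. A hub has group $\mathbb Z$, a gate has group $\pi_1(\Phi)$, and the $i$-th track piece has group $\Gamma_i\times\mathbb Z$. A pebble has the group of a pair of pants. We regard it as an AND gate whose inputs are the track piece and a formal source, the latter carrying the meridian of $\lambda_i$.

Let $T$ be the Bass--Serre tree, let $p_1,\dots,p_s$ be vertices representing the sources, and let $K_j=G_{p_j}$. The group of the $j$-th component of $\partial_-Z$ maps onto $K_j$, by collapsing the $1$-handle on $\partial N(J)$ and killing the slope named above. The group $G$ is the quotient of $\pi_1(Z)$ by the kernels of these maps.

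A \emph{port group} is the stabilizer of an edge at a gate vertex of $T$, and its \emph{type} is the corresponding port. The ports of a gate are distinct essential simple closed curves in $\Phi$, so different edges at a gate vertex have trivially intersecting stabilizers. All edges at a hub vertex or track vertex have the same stabilizer. Hence the fixed set of an edge group is exactly the star of a hub vertex or track vertex.

Fix a vertex $z_i$ of $T$ over the $i$-th track piece. The edges at $z_i$ correspond to the vertices and edges of the universal cover $\widetilde R_i$, and to the lifts of $D$. We place $D$ in the vertex disk given by $x_0$, fix a lift $\tilde x_0$ of $x_0$, and let $\widetilde D_i$ be the corresponding lift of $D$.

If $A$ is a subgroup of a gate group $Q$, the \emph{ports of $A$} are the $A$-orbits of edges at the gate vertex which have nontrivial stabilizer in $A$.

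\begin{lem}\label{ports}
In each of the following cases, $A$ contains the whole port group of each of its ports.
\begin{enumerate}
\item If $A=Q$, there is one port of each type.
\item In a door, let $A$ be conjugate to the group $P$ of the pair of pants $\Phi-m$. Then $A$ has two ports of type $m$, one of type $u$, and no others.
\item In a door, let $A\neq Q$ be generated by a port group of type $m$ and one of type $c$. Then $A$ has only these two ports.
\item In a switch, let $Q=A_1*A_2*A_3$, where the $A_j$ are port groups of the three input types, and let $A=A_1*A_2$. Besides these two ports, $A$ has at most one other, and it is of an output type.
\end{enumerate}
\end{lem}

\begin{proof}
The first two cases are clear. In the third, Kurosh's theorem for $Q=\langle m\rangle*\langle c\rangle$ gives a free factor of $A$ for each port of type $m$ or $c$. As $A$ has rank two, there are just two such ports. A port of type $u$ would give a closed boundary curve in the cover of $\Phi$ corresponding to $A$. Since $H_1(A)\to H_1(Q)$ is an isomorphism, this curve would be null-homologous in the cover. The cover would then be compact with Euler characteristic $-1$, so that $A=Q$.

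In the fourth case $A$ is a free factor, so it is malnormal and closed under taking roots. Hence it has at most one port of each type, with full port group. Homology excludes the third input. Suppose that $A$ contains conjugates of both $o$ and $o'$. Suitably oriented, these are homologous, and they are primitive in $Q$ and hence in $A$. By Nielsen's theorem, homologous primitive elements of a free group of rank two are conjugate. But $o$ and $o'$ are not isotopic.
\end{proof}

\section{Moving the Pebbles}\label{sec:move}

We now define $S$ and show that $H$ preserves it.

\subsection{The Steps}

Let $U_0$ be a regular neighborhood of $N(J)\cap Z$ in $Z$. It arises from a collar of $\partial_-Z$ by one $2$-handle for each component, and it absorbs the sources. We grow $U$ by the following steps.

\paragraph{AND gates} Once both inputs lie in $U$, attach a $1$-handle along an arc in $\Phi$ joining them. Then $U$ absorbs the gate and its output hub. For the buffer of a vertex $v$, it absorbs a thin collar of the port of $v$.

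\paragraph{Switches} A switch has two steps. For the first, choose an output, say $o$. Attach a $1$-handle joining $k$ to $k'$ within the pair of pants cut off by $o$. Then $U$ absorbs a neighborhood of this pair of pants in the face $\Phi\times0$, and the hub of $o$. The second step is available once $\kappa$ lies in $U$. Attach a $1$-handle joining $o$ to $k''$ within the other pair of pants. Then $U$ absorbs the switch and its other output hub.

\paragraph{Doors} A door also has two steps. Let $A\subset\Phi$ be the annulus glued to the port of $e$. The first step is available once the ports of both ends of $e$ lie in $U$. Join these ports to the two ends of the port arc of $e$ by arcs in $\Sigma$ which follow $R_i$. We take all such arcs disjoint from each other and from $D$. Their products with $S^1$ are annuli with one free boundary circle, so $U$ absorbs them. Attach a $1$-handle joining the two components of $\partial A$ within $(\Phi-A)\times0$. Then $U$ absorbs $(\Phi-A)\times[0,\frac12]$ and $u_e$.

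The second step is available once $c_e$ lies in $U$. Attach a $1$-handle along a vertical arc from $c\times1$ to $(\Phi-A)\times\frac12$. Then $U$ absorbs $N(c)\times[\frac14,1]$. Attach a $2$-handle with core $(A-N(c))\times\frac38$. Now $U$ absorbs the door and a thin collar of the port of $e$.

\paragraph{Pebbles} Choose an arc in $\Sigma$ from the part already in $U$ to $\partial D$. Then $U$ absorbs its product with $S^1$, which ends in a circle $f$ on the torus $\partial D\times S^1$. Join this torus to $\partial N(\lambda_i)$ by an annulus made of circles parallel to $\lambda_i$. The annulus meets $f$ in one point. Attach a $1$-handle along a spanning arc which starts at that point. Then $U$ absorbs the annulus. The rest of the torus is a disk, along which we attach a $2$-handle. What remains of the pebble is a collar of the inner torus, so $U$ absorbs the pebble and its output hub.

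\medskip After all steps have been made, $U$ contains all hubs and gates, and its complement in each track piece is a boundary collar. So any order in which each step is available at its turn is a run.

\subsection{The Isotopies}

Let $(v_1,v_2)$ be a vertex of $R_1\times R_2$, and place the $i$-th disk $D$ in $D_{v_i}$. A \emph{vertex run} begins with the first steps of the switches involving $v_1$ or $v_2$, choosing the outputs assigned to these vertices. It continues with the conjunctions of $v_1$ and $v_2$, then the pebbles, using arcs within $D_{v_i}$, and then the gate of $\kappa$. After this all switches can be completed, and all remaining steps follow.

The resulting splitting does not depend on the order of independent steps, by (R2). If the first step of a switch is not needed to reach $\kappa$, we can postpone it until just before the second step. So its choice of output is irrelevant, by (R3). Moreover, directly after the step of the $i$-th pebble, $U$ absorbs all of the block over $D_{v_i}$. Hence moving $D$ within $D_{v_i}$ only changes the run by an isotopy.

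\begin{defn}
Let $Z=V\cup_SV'$ be the Heegaard splitting given by a vertex run at $x_0$.
\end{defn}

\begin{prop}\label{positive}
If $\gamma\in H$, then $\varphi_\gamma(S)$ is isotopic to $S$.
\end{prop}

\begin{proof}
Consider an edge of $C$, say $e\times v_2$, where $e$ joins $v$ to $v'$ in $R_1$. We show that dragging the first disk along $e$ carries the splitting for $(v,v_2)$ to the splitting for $(v',v_2)$.

In each switch involving $v_2$ or a vertex of $R_1$, choose the output assigned to that vertex. In each switch involving $e$, choose the output assigned to $e$. These choices do not conflict, because $(e,v_2)$ is not forbidden. Without using $\kappa$, we can now carry out the conjunctions of $v_2$ and of all vertices of $R_1$, the first steps of all doors of $R_1$, the conjunction of $e$, and the second step of the door of $e$.

At this stage $U$ contains the product of $S^1$ with an arc which runs from the port of $v$, along the port of $e$, to the port of $v'$. Place $D$ beside this arc, on the side facing away from the port of $e$, and use a short transversal for the step of the first pebble. Continue with the second pebble, the gate of $\kappa$, and all remaining steps. Sliding $D$ and the transversal along the arc is an isotopy of this run.

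At the start of the slide, the transversal lies in $D_v$ and ends on the collar of the port of $v$. The step of the pebble is then independent of all doors. So (R2) and (R3) turn the run into a vertex run at $(v,v_2)$. The same holds at the other end.

Following a loop in $C$ based at $x_0$ shows that the corresponding pushing map preserves $S$ up to isotopy. By Lemma~\ref{tracks}, this gives all of $H$.
\end{proof}

\section{Regular Chains}

Let $F$ be the quotient of $\pi_1(V)$ obtained by replacing the group of the $j$-th component of $\partial_-Z$ with $K_j$. It is the free product of the $K_j$ and a free group, and inclusion induces an epimorphism $\theta\colon F\to G$. In this section we find a set $\cP$ of chains to which Proposition~\ref{folding} applies.

\subsection{Standard Sets}

Let $\cU$ be a $G$-set for which each $T_a$ is a nonempty tree. A vertex of $\cT(\cU)$ over a gate is a \emph{leaf} if its stabilizer is a port group. A leaf has valence one and has a type. A hub is \emph{on} if $\cT(\cU)$ has a vertex over it. Statements about vertices over track pieces are made after translating them to lie over $z_i$.

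\begin{defn}[Standard set]
The $G$-set $\cU$ is \emph{standard} if the following conditions hold.
\begin{enumerate}
\item[(a)] Over each gate there is at most one orbit of \emph{main} vertices, with stabilizer as in case 1, 2 or 4 of Lemma~\ref{ports}. A door is \emph{open} in case 1 and \emph{held} in case 2. Over a held door there may also be one orbit of \emph{decoys}. The stabilizer of a decoy is generated by a port group of type $m$ and one of type $c$, and may equal $Q$. All other vertices over gates are leaves.
\item[(b)] Vertices over hubs have the full hub group as stabilizer. Over a source there is exactly one orbit of them. Over any other hub, each is joined to a main vertex or a decoy by its edge over the output which feeds that hub.
\item[(c)] Call a vertex of $R_i$ \emph{on} if its buffer has a main vertex. If the door of $e$ has a main vertex, both ends of $e$ are on. The vertices of $\cT(\cU)$ over $z_i$ correspond equivariantly to the components $Y$ of the subgraph of $\widetilde R_i$ formed by the lifts of the on vertices and of the edges with open doors. The edge at $Y$ over a vertex $\tilde v$ ends in a main vertex if and only if $\tilde v\in Y$. If the door of $e$ has a main vertex, the edge at $Y$ over $\tilde e$ ends in a main vertex if and only if $Y$ contains an end of $\tilde e$.
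\item[(d)] Let $w$ be a vertex over a held door, joined to $Y$ by an edge over $\tilde e$. Let $w^*$ be the main vertex joined, over the same edge of $T$, to the component containing the end of $\tilde e$ nearer to $Y$. If $w$ is a decoy, then $G_w$ and $G_{w^*}$ generate $Q$.
\end{enumerate}
\end{defn}

If $w$ is itself a main vertex, then $w^*=w$. Decoys do not occur in the runs of Section~\ref{sec:move}, but swaps can produce them. The set $\cU_0$ is standard.

By (a) and (b), if the buffer of a conjunction has a main vertex, then all hubs in its list are on. This has two consequences.
\begin{enumerate}
\item[(C1)] If a vertex is on, or the door of an edge is open, then all hubs assigned to that vertex or edge are on.
\item[(C2)] If some $c_e$ is on, in particular if some door is open, then every door of that track has a main vertex.
\end{enumerate}

\begin{defn}[Regular pair]
Let $\cU$ be standard. Two vertices $w,w'$ of $\cT(\cU)$ over the same gate vertex of $T$, with group $Q$, determine a local pair in $\cU$. It is \emph{regular} in the following cases.
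\begin{enumerate}
\item[(J1)] The gate is an AND gate without main vertex. The vertices are leaves of the two input types, and their stabilizers generate $Q$.
\item[(J2)] The gate is a switch without main vertex. The vertices are leaves with stabilizers $A_1,A_2$ as in case 4 of Lemma~\ref{ports}.
\item[(J3)] The gate is a switch, $w$ is a main vertex as in case 4, and $w'$ is a leaf of the remaining input type. Their stabilizers generate $Q$.
\item[(J4)] The gate is the door of an edge $e$ and has no main vertex. The vertices are leaves of type $m$, and their stabilizers generate a conjugate of $P$. One is joined to the initial vertex, and the other to the terminal vertex, of the lift of $e$ over which its edge lies. (By (C2), the components in (c) are single vertices.)
\item[(J5)] The gate is a held door without decoy, $w$ is a main vertex or a leaf of type $m$, and $w'$ is a leaf of type $c$. The groups $G_{w^*}$ and $G_{w'}$ generate $Q$.
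\end{enumerate}
\end{defn}

By Lemma~\ref{ports}, the vertices $w$ and $w'$ have no edges over a common edge of $T$. So the two trees of a regular pair meet in a single vertex. As $w$ and $w'$ lie in different orbits, a regular pair is never a loop.

\begin{lem}\label{structure}
Identifying a regular pair in a standard set $\cU$ gives a standard set $\cU'$. Over all other gates, the map $\cT(\cU)\to\cT(\cU')$ preserves vertex stabilizers and misses only leaves, with one exception. If the pair opens a door, then leaves may be folded onto existing main vertices or decoys, and decoys may be folded onto main vertices, opening their doors. This never happens over a switch.
\end{lem}

\begin{proof}
We build $\cT(\cU')$ and recognize it by Remark~\ref{recognize}. Identify $w$ with $w'$ equivariantly. The new vertex has stabilizer $\langle G_w,G_{w'}\rangle$. It is a main vertex, except that (J5) with $w$ a leaf creates a decoy, which satisfies (d).

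Suppose first that we are not in (J5) with $w$ a main vertex. The edges at the new vertex then have distinct images in $T$. In (J4) this is because two generators of a free group of rank two generate non-conjugate subgroups; in the other cases the types differ. By Lemma~\ref{ports}, any missing port is an output. For each of these add an orbit of edges. End each new edge in a new hub vertex or track vertex with the same stabilizer, together with its star of leaves. For the buffer of $v$, the new track vertices are the components $\{\tilde v\}$. Conditions (a)--(d) hold.

In the remaining case the door of $e$ opens. Its two orbits of edges of type $m$ must be folded together. This identifies the components at the two ends of each $\tilde e$, as (c) requires, and their stars must be folded together in turn. A leaf is absorbed by the vertex it is folded onto, without changing the stabilizer of that vertex.

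It remains to see when two other vertices can meet. Over a given edge at $z_i$, at most one edge leads to a decoy. At most one leads to a main vertex, except at a held door. There the two such edges start at the two ends of an edge of the tree $\widetilde R_i$, and these ends are not connected by other edges. So the only remaining possibility is that a decoy $y$ is folded onto a main vertex. This main vertex is $y^*$, again because $\widetilde R_i$ is a tree. By (d) that door opens, and we repeat the argument for it. If $G_y=Q$, two orbits of vertices over its output hub are also folded together, along with their stars. This absorbs only leaves, since over a vertex of an AND gate there is at most one main vertex. There are finitely many doors, so the process ends.
\end{proof}

\subsection{Swaps}

\begin{defn}[Regular chain]
A chain is \emph{regular} if all its pairs are regular and one of them lies at the gate of $\kappa$.
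\end{defn}

\begin{lem}\label{swap}
A swap turns a regular chain into a regular chain.
\end{lem}

\begin{proof}
Let $\rho$ be a regular pair in $\cU$, with quotient $\cU'$. Let $\pi$ be a local pair in $\cU$ whose image $\pi'$ in $\cU'$ is regular. The trees of $\pi'$ meet in a single vertex of $T$. So $\pi$ is given by two vertices $w,w'$ over that vertex, and they map to the vertices of $\pi'$. We must show that $\pi$ is regular, and that the image of $\rho$ after identifying $\pi$ is regular.

\paragraph{Different gates} Suppose that $\rho$ and $\pi$ lie at different gates. A preimage of a leaf is a leaf with the same stabilizer. By Lemma~\ref{structure}, a preimage of a main vertex of a switch is a main vertex with the same stabilizer. This shows that $\pi$ is regular if $\pi'$ is as in (J1)--(J4). In (J5) the door is already held in $\cU$ and has no decoy. The vertex $w$ is a main vertex or a leaf of type $m$. The assignment $w\mapsto w^*$ commutes with the map to $\cT(\cU')$, since opening other doors does not change which end of $\tilde e$ is nearer. So $\pi$ is regular in this case too.

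Now identify $\pi$. By Lemma~\ref{structure}, the vertices of $\rho$ keep their stabilizers, except that in (J5) a leaf $y$ of type $m$ may be folded onto $y^*$. In all cases the image of $\rho$ is regular.

\paragraph{The same gate} If the gate is a door, then $\rho$ is as in (J4) and $\pi'$ is as in (J5). Then $\cT(\cU)$ has a leaf of type $c$ over a door without main vertex, which contradicts (C2).

Otherwise the gate is a switch, $\rho$ is as in (J2) with stabilizers $A_1,A_2$, and $\pi'$ is as in (J3). The preimages of the main vertex are the translates of the two leaves of $\rho$ under $A_1*A_2$. After a translation we may assume that $w$ is one of these leaves, say the one with stabilizer $A_1$. The cyclic groups $A_1,A_2,G_{w'}$ generate the free group $Q$ of rank three, so $Q$ is their free product. Hence $\pi$ is as in (J2), and the image of $\rho$ is as in (J3).
\end{proof}

\subsection{Positions}

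Given a regular chain, let $\cU_*$ be the $G$-set reached directly after the pair at the gate of $\kappa$. Both pebbles have main vertices in $\cT(\cU_*)$. So exactly one component $Y_i\subset\widetilde R_i$ is joined to a main vertex by its edge over $\widetilde D_i$. The \emph{position} of the chain is the $1$-skeleton of $Y_1\times Y_2$. Let $\widetilde C$ be the preimage of $C$ in $\widetilde R_1\times\widetilde R_2$.

\begin{lem}\label{position}
The position lies in a component of $\widetilde C$, and swaps do not change this component.
\end{lem}

\begin{proof}
The hub $\kappa$ is not on before $\cU_*$. So no switch has a main vertex with stabilizer $Q$ in $\cT(\cU_*)$. By Lemma~\ref{ports}, each switch has at most one output hub on. By (C1), an edge with open door and an on vertex never form a forbidden pair. Thus the position, which is connected, lies in $\widetilde C$.

A swap either leaves $\cU_*$ unchanged or moves one pair past the pair at the gate of $\kappa$. In the second case, one of the two sets $\cU_*$ is a quotient of the other. So one position contains the other.
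\end{proof}

Let $\cP$ be the set of regular chains whose position lies in the component of $\widetilde C$ containing $\tilde x_0$. Note that $\delta\tilde x_0$ lies in this component if and only if $\delta\in H$.

\begin{prop}\label{allgood}
Every history of every diagram of $\theta$ yields a chain in $\cP$.
\end{prop}

\begin{proof}
The set $\cP$ is closed under swaps by Lemmas~\ref{swap} and~\ref{position}, and none of its pairs is a loop. By Proposition~\ref{folding}, it is enough to find one such history.

Take a vertex run at $x_0$. Let $\cU_j$ be the set of components of the preimage of $U_j$ in the regular cover of $Z$ with group $G$. The $2$-handles do not affect components, so $\cU_j$ arises from $\cU_{j-1}$ by identifying the pair $(a,b)$ at the feet of a lift of the $j$-th $1$-handle. Inductively, by Lemma~\ref{structure}, this pair is regular. Indeed, the steps of AND gates and pebbles give (J1), the two steps of a switch give (J2) and (J3), and the two steps of a door give (J4) and (J5). So we have a regular chain, and its position is $\tilde x_0$.

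Slide the feet of the $1$-handles, in order, down to the collar of $\partial_-Z$. This gives an $F$-tree as in Section~\ref{sec:fold}, with one orbit of edges for each $1$-handle. In the quotient $G$-graph, the subgraph spanned by the vertices and the first $j$ orbits has $\cU_j$ as its set of components. Map an edge of the $j$-th orbit to a path which runs within $T_a$ to the vertex $T_a\cap T_b$, and then within $T_b$. Treat the orbits in order, and activate the edges of each path from both ends. All these steps are silent except the last for each path, which joins $(a,b)$. This history yields our chain.
\end{proof}

\section{Stabilizers and Undecidability}

It remains to pass from chains to homeomorphisms of $M$. Call a homeomorphism of $M$ \emph{pure} if it preserves $S$ and is the identity on $E_-\cup E_+$.

\begin{lem}\label{pure}
The classes of pure homeomorphisms have finite index in the stabilizer of the isotopy class of $S$ in the mapping class group of $M$.
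\end{lem}

\begin{proof}
Up to index two, a homeomorphism preserving $S$ preserves its sides $V\cup E_-$ and $V'\cup E_+$. These are irreducible, and $\partial E_\pm$ is incompressible in them. So $V$ and $V'$ are the characteristic compression bodies of $S$, which are unique up to isotopy \cite[Theorem 2.1]{Bon}. We may therefore assume that the homeomorphism preserves $E_-$ and $E_+$. An excellent manifold has finite mapping class group \cite[Proposition 27.1]{Joh}.
\end{proof}

Let $\overline G$ be the quotient of $G$ by the normal closure of all edge groups. By Section~\ref{sec:embed}, the map $\pi_1(Z)\to\Pi$ factors through $\overline G$.

\begin{prop}\label{negative}
For each pure homeomorphism $\psi$ there is $\delta\in H$ such that $\psi$ and $\varphi_\delta$ induce the same outer automorphism of $\overline G$.
\end{prop}

\begin{proof}
As $\psi$ preserves $V$ and fixes $\partial Z$, it induces automorphisms of $F$ and $G$ which are compatible with $\theta$ and preserve the conjugacy class of each $K_j$. It also preserves the conjugacy class of each edge group, and of the fourth boundary curve of each switch, because all of these are carried by $\partial Z$.

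\paragraph{The action on $T$} Each edge group fixes exactly the star of one hub vertex or track vertex. So $\psi$ permutes these vertices, preserving their orbits.

Next consider a gate. The group of an AND gate is the group of a pair of pants. The group of a door is generated by the groups of $\Phi-m$ and $\Phi-c$, which share $u$. The group of a switch is generated by the groups of the two pairs of pants which share $o$. For each of these pairs of pants, $\psi$ sends the boundary elements $x,y,xy$ to elliptic elements. The images therefore have a common fixed vertex \cite[I.6.5]{Ser}. This vertex lies in at least two distinct stars, so it is a gate vertex. It lies over the original gate, because no other gate is adjacent to all the hubs and track pieces involved. For a door or a switch, the two vertices obtained in this way are adjacent to the same vertex over the hub of $u$ or $o$. That vertex has only one edge for each port, so the two vertices coincide.

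Thus $\psi$ maps each gate group into a conjugate of itself, and so does $\psi^{-1}$. Hence $\psi$ induces an automorphism of $T$ which is the identity on $T/G$.

\paragraph{The action at the tracks} Transport the diagram and the history from the proof of Proposition~\ref{allgood} by $\psi$. We obtain a history of another diagram of $\theta$. By that proposition, the transported chain also lies in $\cP$.

Fix $i$, and compose $\psi$ with an element of $G$ so that it fixes $z_i$. It then permutes the vertices and the edges of $\widetilde R_i$, preserving their images in $R_i$. Consider either chain directly after the pair (J4) at the door of $e$. By (c), a vertex $\tilde v$ is an end of $\tilde e$ if and only if some vertex over $z_i$ is joined to main vertices over both $\tilde v$ and $\tilde e$. So $\psi$ preserves incidence in $\widetilde R_i$, and is a deck transformation. Composing with an element of $\Gamma_i$, we may assume that it is the identity on $\widetilde R_i$.

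Then $\psi$ commutes with the action of $\Gamma_i$ on the edges at $z_i$. So it sends $g\widetilde D_i$ to $g\delta_i^{-1}\widetilde D_i$, for some $\delta_i\in\Gamma_i$ and all $g\in\Gamma_i$. The transported chain has position $\delta\tilde x_0$, where $\delta=(\delta_1,\delta_2)$. Therefore $\delta\in H$.

The homeomorphism $\varphi_\delta$ acts on the edges at $z_1$ and $z_2$ in the same way. So $\chi=\varphi_\delta^{-1}\psi$ agrees with an element of $G$ on the star of each track vertex. The group $\overline G$ splits over the same graph $T/G$, with all edge and vertex groups trivial except for $\Gamma_1$ and $\Gamma_2$. On the Bass--Serre tree of this splitting, $\chi$ agrees with an element of $\overline G$ on every star. Edge stabilizers are trivial, so adjacent stars give the same element. Hence $\chi$ acts as a single element of $\overline G$, and it induces an inner automorphism.
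\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}]
Let $H'=\{\gamma:\varphi_\gamma(S)\text{ is isotopic to }S\}$. By Proposition~\ref{positive}, $H\le H'$. By Lemma~\ref{pure}, the elements $\gamma$ for which $\varphi_\gamma$ is isotopic to a pure homeomorphism form a subgroup of finite index in $H'$. We show that each such $\gamma$ lies in $H$.

By Proposition~\ref{negative} there is $\delta\in H$ such that $\varphi_\gamma$ and $\varphi_\delta$ agree on the image of $\pi_1(Z)$ in $\Pi$, up to conjugation by some $g\in\Pi$. This image contains $\Gamma_1,\Gamma_2,t_1,t_2$. By (\ref{action}), $g$ centralizes $\Gamma_1$, so $g\in\Pi_0$. Moreover $g\gamma_i^{-1}t_ig^{-1}=\delta_i^{-1}t_i$. The normal form in a free product gives $g=1$ and $\gamma=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
Use the blocks in $W_6$ from Lemma~\ref{examples}. Then $\overline G\to\Pi=F_6$ is onto. By Proposition~\ref{negative}, every pure homeomorphism induces an element of $H$ in $\mathrm{Out}(F_6)$. The theorem follows from Proposition~\ref{positive} and Lemma~\ref{pure}.
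\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There is a torsion-free finitely presented group $\Lambda=\langle a,b\mid r_1,\dots,r_l\rangle$ with unsolvable word problem. Indeed, the Boone--Britton group \cite{Bri} is built from a free group by HNN extensions, so it is torsion-free. The Higman--Neumann--Neumann embedding into a two-generator group preserves finite presentability and torsion-freeness \cite[Theorem IV.3.1]{LS}.

Identify each $\Gamma_i$ with the free group on $a,b$. Following Mihailova \cite{Mih}, let $H$ consist of the pairs whose two entries agree in $\Lambda$. It is generated by $(a,a)$, $(b,b)$ and the $(r_j,1)$. Let $S$ be the surface given by Lemma~\ref{examples} and Theorem~\ref{real}.

Fix piecewise linear representatives of $S$, $\varphi_{(a,1)}$ and $\varphi_{(b,1)}$ with rational vertices. From a word $w$ in $a,b$ we can then compute the surface $S_w=\varphi_{(w,1)}(S)$. If $w=1$ in $\Lambda$, then $S_w$ is isotopic to $S$. Conversely, if $S_w$ is isotopic to $S$, then $(w^n,1)\in H$ for some $n\geq1$. As $\Lambda$ is torsion-free, $w=1$ in $\Lambda$. An algorithm deciding isotopy to $S$ would therefore solve the word problem in $\Lambda$.
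\end{proof}

\end{document}
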